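\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,tikz-cd}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{exm}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\bL}{\mathbb L}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\fX}{\mathfrak X}
\newcommand{\KK}{\mathrm K}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\HC}{\mathrm{HC}}
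\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cts}{\mathrm{cts}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\fl}{\mathrm{fl}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Afd}{\mathrm{Afd}}
\newcommand{\Sym}{\mathrm{Sym}}

\begin{document}
\title[The $p$-adic deformation problem for proper schemes]{The $p$-adic deformation problem for the $K$-theory of arbitrary proper schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a proper scheme over the ring of integers of a $p$-adic field that is either discretely valued with perfect residue field or perfectoid. We prove that a rational class in any $K$-group of the special fiber lifts to continuous $K$-theory exactly when its rigid Chern character specializes into the derived Hodge filtration of the generic fiber. Both fibers may have arbitrary singularities. We also show that the obstruction to lifting modulo $p^n$ has order $p^{n\delta+O(1)}$, where $\delta$ is the number of steps by which the Chern character misses the Hodge filtration. The criterion fails over every discretely valued field with imperfect residue field, and its algebraic counterpart fails for singular generic fibers.
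\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a complete nonarchimedean field of mixed characteristic $(0,p)$, with ring of integers $\cO_K$ and residue field $k$. For a proper $\cO_K$-scheme $X$, put $X_n=X\otimes\Z/p^n$ and $\KK^\cts(X)=\lim_n\KK(X_n)$. The $p$-adic deformation problem asks for the image of
\[
\KK_j^\cts(X;\Q)\longrightarrow \KK_j(X_k;\Q).
\]

Suppose that $K$ is discretely valued and $k$ is perfect. For $X$ smooth and $j=0$, the image consists of the classes whose crystalline Chern character lies in the Hodge filtration. Bloch--Esnault--Kerz \cite{BEK} proved this for projective $X$, unramified $K$ and large $p$, and Antieau--Mathew--Morrow--Nikolaus \cite[Theorem D]{AMMN} removed these restrictions. Binda--Lundemo--Merici--Park \cite[Theorem B]{BLMP} extended the result to semistable $X$, still for $j=0$, by means of the Hyodo--Kato Chern character. Gregory--Langer \cite{GL} have a related result for log motivic cohomology. For more general $X$ and $j$, an obstruction class was constructed by Beilinson \cite{Bei} and in \cite[Theorem E]{AMMN}, but it was not identified with a characteristic class. Beilinson lists this identification, for arbitrarily singular special fibers, as a question left open in \cite[\S0.2]{Bei}.

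\subsection{The rigid Chern character as the obstruction}
We make the identification for all $X$ and $j$. The rigid Chern character and the specialization map (Constructions \ref{const:ch} and \ref{const:sp}) give
\[
\ch_i^\dR\colon \KK_j(X_k;\Q)\xrightarrow{\ \ch_i\ }H^{2i-j}_\rig(X_k)\xrightarrow{\ \spe\ }H^{2i-j}_\dR(X_K/K),\qquad i\ge1.
\]
The target is the cohomology of the Hodge-completed derived de Rham complex. This is Hartshorne's algebraic de Rham cohomology \cite{Bha}. It carries the \emph{derived Hodge filtration}
\[
F^sH^q_\dR(X_K/K)=\ker\bigl(H^q_\dR(X_K/K)\to H^q(X_K,\dR_{X_K/K}/F^s)\bigr),
\]
which is the ordinary Hodge filtration when $X_K$ is smooth.

\begin{thmalpha}[See Section \ref{sec:order}]\label{A}
Let $K$ be discretely valued with perfect residue field, or perfectoid. Let $X$ be a proper $\cO_K$-scheme of finite presentation, let $j\in\Z$, and let $x\in\KK_j(X_k;\Q)$. The following are equivalent:
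\begin{enumerate}
\item $x$ lifts to $\KK_j^\cts(X;\Q)$;
\item $x$ lifts to $(\lim_n\KK_j(X_n))\otimes\Q$;
\item $\ch_i^\dR(x)\in F^iH^{2i-j}_\dR(X_K/K)$ for all $i\geq1$.
\end{enumerate}
\end{thmalpha}

The scheme $X$ need not be flat or reduced, and $K=\mathbb C_p$ is allowed. For $K$ discretely valued, $X$ semistable and $j=0$, we recover \cite[Theorem B]{BLMP}; see Remark \ref{rmk:HK}.

\subsection{The order of the obstruction}
Theorem \ref{A} comes with a quantitative form, which also describes the classes that do not lift. For an integral class $x\in\KK_j(X_k)$, put
\begin{align*}
\nu_n(x)&=\min\{a\ge0: p^ax\text{ lifts to }\KK_j(X_n)\},\\
\delta(x)&=\min\{d\ge0:\ch_i^\dR(x)\in F^{i-d}H^{2i-j}_\dR(X_K/K)\text{ for all }i\ge1\}.
\end{align*}
Both numbers are finite.

\begin{thmalpha}[See Section \ref{sec:order}]\label{B}
For $K$, $X$ and $j$ as in Theorem \ref{A} and every $x\in\KK_j(X_k)$,
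\[
\nu_n(x)=n\,\delta(x)+O(1)\qquad(n\to\infty).
\]
If $K$ is discretely valued, then $\nu_n(x)\le n\,\delta(x)+c$ with $c$ depending only on $X$ and $j$.
\end{thmalpha}

In particular, if $\liminf_n\nu_n(x)/n<1$, then a nonzero multiple of $x$ lifts to $\KK_j^\cts(X)$. The closest earlier result is due to Hu \cite{Hu}. For $X$ smooth over $W(k)$ of dimension at most $p-6$, he gives an exact obstruction to lifting a $\KK_0$-class from $X_m$ to $X_n$. The complexes of Lemma \ref{lem:Zn} are derived versions of his. Theorem \ref{B} allows a bounded error, and it needs no condition on $p$, the ramification or the singularities.

\subsection{The fiber square}
Both theorems rest on a statement that does not require properness. Below, $D(\fX_K)$ is the analytic derived de Rham cohomology of the rigid generic fiber.

\begin{thmalpha}[See Section \ref{sec:square}]\label{C}
Let $K$ be discretely valued with perfect residue field. For separated $p$-adic formal schemes $\fX$ topologically of finite type over $\cO_K$, there is a natural cartesian square of spectra
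\[
\begin{tikzcd}
\KK^\cts(\fX;\Q)\ar[r]\ar[d]&\KK(\fX_k;\Q)\ar[d,"(\spe\circ\ch_i)_i"]\\
\prod_{i\ge1}F^iD(\fX_K)[2i]\ar[r]&\prod_{i\ge1}D(\fX_K)[2i].
\end{tikzcd}
\]
\end{thmalpha}

The reduction to classifying spaces in its proof is taken from \cite[\S4]{AMMN} and \cite[\S5]{BLMP}. The new step is to pass to the generic fiber first. We regard Beilinson's boundary map as a map of presheaves on affinoid spaces. Locally for the analytic topology, the special fiber becomes the spectrum of a valuation ring, so its singularities and its negative $K$-groups disappear. As a result, the natural maps from $K$-theory to weight $i$ de Rham cohomology form a single line.

\subsection{The limits of the statement}
One might hope to allow every base field, to use Deligne's Hodge filtration, or to lift algebraically. Each of these is false.

\begin{thmalpha}[See Section \ref{sec:ex}]\label{D}
\leavevmode
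\begin{enumerate}
\item Let $K$ be any complete discretely valued field of mixed characteristic with imperfect residue field. There are an abelian scheme $X/\cO_K$ and a class in $\KK_1(X_k;\Q)$ that has zero crystalline Chern character and does not lift to $\KK_1^\cts(X;\Q)$.
\item Theorem \ref{A} is false if $F^\bullet$ is replaced by Deligne's Hodge filtration.
\item There are a flat projective $\Z_p$-scheme $X$ and a class $x\in\KK_0(X_{\F_p};\Q)$ that lifts to $\KK^\cts_0(X;\Q)$, such that $\ch_2^\dR(x)$ is not $\ch_2$ of any class in $\KK_0(X_{\Q_p};\Q)$.
\end{enumerate}
\end{thmalpha}

Part (3) adapts Bloch's counterexample to the Hodge conjecture for singular varieties \cite[Appendix A]{Jan}. Algebraization for \emph{smooth} generic fibers contains the $p$-adic variational Hodge conjecture, and we neither prove nor disprove it.

\subsection{Notation}
All schemes and formal schemes are quasi-compact and separated. We write $\KK$ for nonconnective $K$-theory and $\KK(-;\Q)$ for its rationalization. The derived de Rham complex $\dR_{R/S}$ has Hodge filtration $F^\bullet$ with $\gr^a=\wedge^a\bL_{R/S}[-a]$, and we omit $S$ when $S=\Z$. Filtered complexes are always completed for their filtrations. Tensor products of complexes are derived, and $(-)^\wedge$ is derived $p$-completion. By Zariski descent, the value of any of these invariants on a scheme is a finite limit of its values on affine opens.

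If $p$ is nilpotent in $R$ and $I$ is a nilpotent ideal, then each $\KK_q(R,I)$ is killed by a power of $p$ \cite[Theorem A]{GH}, and $\KK(R,I)\simeq\TC(R,I;\Z_p)$ \cite{DGM}. Passing to filtered colimits, we see that dividing an $\F_p$-scheme by a nil ideal does not change $\KK[1/p]$. In particular $\KK(X_1)[1/p]\simeq\KK(X_k)[1/p]$.

\section{Relative $K$-theory with bounded denominators}\label{sec:bounded}

We need the Beilinson fiber sequence with denominators that do not depend on the ring. This point of view comes from \cite[\S1]{Bei}.

\begin{df}
A map $G\to G'$ of spectrum-valued functors is a \emph{uniform isogeny} if, for each $q$, one power of $p$ kills $\pi_q$ of its fiber at every object. We write $G\approx G'$ for a finite zigzag of uniform isogenies.
\end{df}

Uniform isogenies are preserved by finite limits. By the Milnor sequence they are also preserved by limits along towers of objects.

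\begin{prop}\label{prop:unif}
On commutative rings $R$ in which $p$ is nilpotent,
\[
\KK(R,pR)\approx\Sigma\HC(R)\approx\bigoplus_{i\ge1}(\dR_R/F^i)[2i-1].
\]
\end{prop}

\begin{proof}
For the first zigzag we follow \cite[\S2]{AMMN}, with all terms $p$-completed. For any ring $R$, there is a natural fiber sequence \cite[\S2.2]{AMMN}
\[
\Sigma(\THH(R)\otimes\Z_{hC_p})_{hS^1}\to\TC(R)\otimes_{\mathbb S}\Z\to\TC(R\otimes_{\mathbb S}\F_p).
\]
It gives natural maps
\[
\TC(R,pR)\leftarrow\mathrm{fib}\bigl(\TC(R)\to\TC(R\otimes_{\mathbb S}\F_p)\bigr)\to\Sigma(\THH(R)\otimes\Z_{hC_p})_{hS^1}\to\Sigma\HC(R).
\]
Each homotopy group of the fiber of each map has finite exponent. For the first map this is \cite[Theorem C]{AMMN}, applied to $R\otimes_{\mathbb S}\F_p\to R/p$. For the others, it holds because the fibers of $\mathbb S\to\Z$, $\Z_{hC_p}\to\Z$ and $\THH(\Z)\to\Z$ have finite homotopy groups. All the functors involved preserve finite products. If the exponents in some degree were unbounded along rings $R_1,R_2,\dots$, the group attached to $\prod_mR_m$ would therefore have infinite exponent, since it has the group attached to each $R_m$ as a summand. So the maps are uniform isogenies.

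For the second zigzag, let $P$ be a polynomial ring over $\Z$. Let $d'$ be $(m+1)d$ on $\Omega^m_P$. There are natural maps of mixed complexes
\[
(\overline C_*(P),b,B)\longrightarrow(\Omega^*_P,0,d')\longleftarrow(\Omega^*_P,0,d),
\]
where $\overline C_*$ is the normalized Hochschild complex. The first sends $a_0\otimes\dots\otimes a_m$ to $a_0\,da_1\cdots da_m$, and the second is $m!$ in degree $m$. Both induce multiplication by $m!$ on the $m$th homology $\Omega^m_P$ \cite[\S\S1.3, 2.3, 3.2]{Lod}. The cyclic complex of $(\Omega^*_P,0,d)$ is $\bigoplus_{i\ge1}\Omega_P^{<i}[2i-2]$. Now pass to a simplicial polynomial resolution of $R$. By connectivity, only finitely many degrees $m$ and finitely many simplicial degrees contribute to a given homotopy group.
\end{proof}

The $i$th summand in Proposition \ref{prop:unif} is $i$-connective. So the sum is also a product, and on a fixed scheme only finitely many $i$ contribute in each degree.

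\begin{lem}\label{lem:flat}
Suppose that the ideal of $p$-power torsion in $\cO_X$ is killed by $p^c$, and let $X^\fl$ be the closed subscheme it defines. Then $\KK(X_n,X_1)\to\KK(X_n^\fl,X^\fl_1)$ is a uniform isogeny of functors of $n$.
\end{lem}

\begin{proof}
Locally, $X^\fl_n\to X_n$ is given by a surjection $R\to R'$ whose kernel is killed by $p^c$. The homotopy groups of the fiber of $R^{\otimes m}\to R'^{\otimes m}$ are then killed by $p^{cm}$. Only finitely many $m$ contribute to each cyclic homology group, so Proposition \ref{prop:unif} applies.
\end{proof}

For $X$ flat over $\Z$, let $M=M(X)$ be the filtered complex with $M/F^m=R\Gamma(X,\dR_X/F^m)^\wedge$. Let $Z_n$ be the ring $\Z$ with the filtration $F^bZ_n=p^{nb}\Z$ for $b\ge0$.

\begin{lem}\label{lem:Zn}
Let $X$ be flat over $\Z$, and fix $i$. Restriction to $X_n$ factors as
\[
M/F^i\to(M\otimes Z_n)/F^i\to R\Gamma(X_n,\dR_{X_n}/F^i),
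\]
and the second map is a uniform isogeny of functors of $n$. Moreover, $M/F^i\simeq\lim_nR\Gamma(X_n,\dR_{X_n}/F^i)$.
\end{lem}

\begin{proof}
By flatness and the K\"unneth formula, the last term is $(M\otimes\dR_{\Z/p^n})/F^i$. Regard $\Z$ as a $\Z[t]$-algebra via $t\mapsto0$. Then $\dR_{\Z/\Z[t]}$ is the completed divided power algebra on $t$, with its divided power filtration \cite[VIII.2.2.2]{Ill}. It receives a filtered map from $\Z[t]$ with the $t$-adic filtration. Base change along $t\mapsto p^n$ gives a map $Z_n\to\dR_{\Z/p^n}$, which on $\gr^b$ is multiplication by $b!$ on $\Z/p^n$. Only $b<i$ matters, and this proves the first assertion. The second follows because the tower $\gr^b\dR_{\Z/p^n}=\Gamma^b(p^n\Z/p^{2n}\Z)$ is pro-zero for $b>0$.
\end{proof}

Taking the limit over $n$ in Proposition \ref{prop:unif} gives the Beilinson fiber sequence
\begin{equation}\label{eq:bei}
\KK^\cts(X;\Q)\to\KK(X_1;\Q)\xrightarrow{\ (\partial_i)\ }\prod_{i\ge1}(M(X)/F^i)[1/p][2i].
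\end{equation}
It is natural in $\Z$-flat schemes $X$, and likewise in flat formal schemes.

\section{The rigid Chern character}\label{sec:ch}

In this section and the next, $K$ is discretely valued and $k$ is perfect.

\subsection{Presheaves on affinoids}
Let $\Afd$ be the category of affinoid $K$-algebras. By a presheaf we mean a covariant functor on $\Afd$, and we use the analytic topology. Stalks are taken at all points $v$ of the adic spectra. A \emph{model} of $A\in\Afd$ is an $\cO_K$-subalgebra $R\subset A$, topologically of finite type, with $R[1/p]=A$. The models form a filtered system with union $A^\circ$. Put
\[
\widetilde A=(A^\circ/p)_\red=\operatorname*{colim}_R\,(R/p)_\red .
\]
The stalk of $A\mapsto\widetilde A$ at $v$ is $(k(v)^+/p)_\red$. This is a valuation ring, being the quotient of one by a prime ideal.

For $m\ge1$ and a model $R$ of $A$, set
\[
D^{<m}(A)=(\dR_{R/\cO_K}/F^m)^\wedge[1/p],\qquad D=D^{<\infty}=\lim_mD^{<m},
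\]
and let $F^mD$ be the fiber of $D\to D^{<m}$. We use the following facts from \cite[\S7.2]{GR} and \cite[\S5]{Guo}. These complexes do not depend on $R$. The graded pieces of $D$ are $\wedge^a\bL^{\rm an}_A[-a]$, where $\bL_A^{\rm an}$ is connective, has finitely generated homology, and commutes with rational localization. For smooth $A$, the complex $D^{<m}(A)$ is the continuous de Rham complex $\Omega_A^{<m}$.

By Tate acyclicity, each $\wedge^a\bL^{\rm an}$ is a sheaf, and it is the limit of its truncations, which are also sheaves. Hence mapping into $D^{<m}$, for $1\le m\le\infty$, turns stalkwise equivalences of presheaves into equivalences. For a presheaf of spaces $T$ and a presheaf of spectra $G$, we write $G(T)=\mathrm{map}(\Sigma_+^\infty T,G)$. This applies in particular when $T$ is a rigid space.

The complex $\bL^\wedge_{\cO_K/\Z}$ is the finite length module $\Omega^1_{\cO_K/W(k)}$. Its positive derived exterior powers are therefore perfect torsion complexes. By the transitivity triangle,
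\begin{equation}\label{eq:absrel}
(\dR_R/F^m)^\wedge\to(\dR_{R/\cO_K}/F^m)^\wedge
\end{equation}
is a uniform isogeny on $\cO_K$-algebras.

\subsection{Tubes}
For a $k$-scheme $Y$ of finite type, define a presheaf by $Y^\sharp(A)=Y(\widetilde A)$. It depends only on $Y_\red$. The next lemma is a variant of Ogus's description of convergent cohomology \cite{Ogu}, and its proof follows the method of \cite{BdJ}.

\begin{lem}\label{lem:tube}
Let $Y$ be a closed subscheme of the special fiber of a smooth affine formal $\cO_K$-scheme $P$, and let $]Y[_P$ be its tube. Then $D(Y^\sharp)\simeq R\Gamma(]Y[_P,\Omega^\bullet)$. Moreover, $D(Y^\sharp)\to D^{<m}(Y^\sharp)$ is an equivalence for every $m\ge1$.
\end{lem}

\begin{proof}
An $A$-point of $]Y[_P$ is a continuous map $\cO(P)\to A^\circ$ whose reduction is a point of $Y(\widetilde A)$. Every point of $Y(\widetilde A)$ arises in this way: it is defined over $(R/p)_\red$ for some model $R$, and it lifts to $P(R)$ by smoothness. Thus $]Y[_P\to Y^\sharp$ is surjective, and its \v Cech nerve is $T_r=\,]Y[_{P^{r+1}}$. It follows that
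\[
D^{<m}(Y^\sharp)\simeq\mathrm{Tot}\,R\Gamma(T_\bullet,\Omega^{<m})\qquad(1\le m\le\infty).
\]
For $m=\infty$, all cosimplicial maps are equivalences, because the de Rham cohomology of the tube is independent of the embedding \cite[\S1]{Ber}. This proves the first assertion.

For the second assertion we may take $P$ to be formal affine $e$-space. The tubes are quasi-Stein, so
\[
R\Gamma(T_r,\Omega^a)=\cO(T_r)\otimes_K\wedge^a\bigl((K^e)^{\oplus\{0,\dots,r\}}\bigr).
\]
The cosimplicial vector space $[r]\mapsto K^{\oplus\{0,\dots,r\}}$ is homotopy equivalent to zero. Hence the totalization vanishes for every $a\geq1$.
\end{proof}

The stalks of $A\mapsto\widetilde A$ are local rings, so $Y\mapsto D(Y^\sharp)$ satisfies Zariski descent. Therefore $D(Y^\sharp)$ is the convergent cohomology of $Y$ for every $Y$. For proper $Y$ it is $R\Gamma_\rig(Y/K)$.

\subsection{Uniqueness of the Chern character}
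Consider the presheaves $\cK(A)=\KK(\widetilde A;\Q)$ and $\mathcal B(A)=B\GL(\widetilde A)$. The assignment $V\mapsto[V]-\operatorname{rk}V$ defines a map $\mathcal B\to\Omega^\infty\cK$.

\begin{prop}\label{prop:unique}
Let $G=D^{<m}$ with $1\le m\le\infty$, and let $i\ge1$. Then $H^*(G(\mathcal B))=K[\ch_1,\ch_2,\dots]$, where $\ch_a$ is the universal Chern character class of degree $2a$. Restriction to $\mathcal B$ identifies the group of homotopy classes of maps of presheaves of spectra $\cK\to G[2i]$ with the line $K\cdot\ch_i$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:tube} to each term of the bar construction of $\GL_r$, taking for $P$ the $p$-completion of that term over $\cO_K$. It shows that $G(B\GL_r^\sharp)$ is obtained from the $p$-completed de Rham cohomology of $B\GL_{r,\cO_K}$ by inverting $p$. Here inverting $p$ commutes with totalization because all terms are coconnective. The de Rham cohomology of $B\GL_{r,k}$ is $k[c_1,\dots,c_r]$ \cite[Theorem 9.2]{Tot}. By Nakayama's lemma, $H^*(G(B\GL_r^\sharp))=K[c_1,\dots,c_r]$. Letting $r$ grow gives the first assertion.

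A valuation ring has $\KK_0=\Z$ and no negative $K$-groups \cite[Theorem 3.3]{KM}. Since $K$-theory commutes with filtered colimits, the map $\Q\oplus\tau_{\ge1}\cK\to\cK$ is a stalkwise equivalence. The constant summand contributes $H^{2i}(G(K))=0$. So we may replace $\cK$ by $\tau_{\ge1}\cK$.

By the plus construction, $\mathcal B(A)\to\Omega^\infty\tau_{\ge1}\KK(\widetilde A)$ is a homology equivalence. The counit of $(\Sigma^\infty,\Omega^\infty)$ thus gives a fiber sequence
\[
Q\to\Sigma^\infty\mathcal B\otimes\Q\to\tau_{\ge1}\cK .
\]
Multiplication by $2$ on $K$-theory induces an endomorphism $\psi$ of this sequence. By the Milnor--Moore theorem, the homotopy groups of the middle term are $\bigoplus_{r\ge1}\Sym^r(\pi_{>0}\cK)$. The map $\psi$ acts on $\Sym^r$ by $2^r$, and the counit is the projection to $\Sym^1$. Hence $\psi-2$ is invertible on $Q$ and zero on $\tau_{\ge1}\cK$.

The long exact sequence now identifies the group of maps $\tau_{\ge1}\cK\to G[2i]$ with the kernel of $\psi^*-2$ on $H^{2i}(G(\mathcal B))$. On cohomology, $\psi^*$ is the ring endomorphism induced by $V\mapsto V\oplus V$, which doubles each $\ch_a$. The kernel is therefore $K\cdot\ch_i$.
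\end{proof}

\begin{const}\label{const:ch}
Let $\ch_i\colon\cK\to D[2i]$ be the map corresponding to the universal class. For $Y$ of finite type over $k$, we obtain
\[
\ch_i\colon\KK(Y;\Q)\to\cK(Y^\sharp)\to D(Y^\sharp)[2i].
\]
This is Gillet's construction \cite{Gil}. On a vector bundle it is the pullback of the universal class. So for proper $Y$ it gives the usual rigid Chern character of the bundle \cite{Pet}, and for smooth proper $Y$ the crystalline one. By Proposition \ref{prop:unique}, any other natural extension of the universal classes to the $K$-theory spectrum agrees with it.

Let $\fX$ be as in Theorem \ref{C}. For an affine open $\operatorname{Spf}R\subset\fX$ and $A=R[1/p]$, the map $R\otimes k\to\widetilde A$ is a point of $\fX_k^\sharp(A)$. These points are compatible, and they define the \emph{specialization map}
\[
\spe\colon D(\fX_k^\sharp)\to D(\fX_K).
\]
If $\fX$ is embedded in a smooth formal scheme $P$, this map restricts forms from $]\fX_k[_P$ to $\fX_K$.
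\end{const}

\section{The fiber square}\label{sec:square}

We need one class that is known not to lift.

\begin{exm}\label{ex:L}
Let $E/\Z_p$ be an elliptic curve with supersingular reduction, and put $S=E\times E$. Let $L$ be the line bundle on $S_{\F_p}$ defined by the graph of Frobenius, and put $\ell=\log[L]\in\KK_0(S_{\F_p};\Q)$. The Chern character of $\ell$ is $c_1(L)$. As a correspondence, $c_1(L)$ acts on $H^1_\dR(E_{\Q_p})$ by the crystalline Frobenius. This operator has slope $1/2$, so it preserves no line. In particular it does not preserve $F^1$. Hence $c_1(L)$ has nonzero image in $H^2(S_{\Q_p},\cO)$.
\end{exm}

\begin{proof}[Proof of Theorem \ref{C}]
Let $R$ range over flat $\cO_K$-algebras topologically of finite type. By \eqref{eq:bei} and \eqref{eq:absrel}, we have natural maps
\[
\partial_i\colon\KK(R/p;\Q)\to D^{<i}(R[1/p])[2i].
\]
By adjunction, they factor through the left Kan extension of $R\mapsto\KK(R/p;\Q)$ along $R\mapsto R[1/p]$. Every map $R\to A$ to an affinoid algebra lands in a model, so the models of $A$ are cofinal in the relevant comma category. The value of the Kan extension at $A$ is therefore
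\[
\operatorname*{colim}_{R\subset A}\KK(R/p;\Q)=\KK(A^\circ/p;\Q)=\cK(A).
\]
Thus $\partial_i$ comes from a map of presheaves $\cK\to D^{<i}[2i]$. By Proposition \ref{prop:unique}, this map is homotopic to $\lambda_i\ch_i$ modulo $F^i$, for some $\lambda_i\in K$. Taking the limit over an affine cover, we obtain
\begin{equation}\label{eq:lambda}
\partial_i\simeq\lambda_i\cdot\spe\circ\ch_i\colon\KK(\fX_k;\Q)\to D^{<i}(\fX_K)[2i],
\end{equation}
naturally in flat $\fX$.

We claim that $\lambda_i\neq0$. On the smooth proper scheme $X=S^i\otimes\cO_K$, consider $x=\ell\boxtimes\dots\boxtimes\ell$. Its Chern character is $c_1(L)^{\boxtimes i}$, which lies in degree $2i$ and has nonzero image in $H^{2i}(X_K,\cO)$. If $\lambda_i=0$, then \eqref{eq:lambda} gives $\partial_a(x)=0$ for all $a$, so $x$ lifts to $\KK_0^\cts(X;\Q)$. But by \cite[Theorem D]{AMMN}, the crystalline Chern character of a class that lifts lies in $\bigoplus_aF^aH^{2a}_\dR$. This is a contradiction.

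Dividing the $i$th factor of \eqref{eq:bei} by $\lambda_i$, we find that $\KK^\cts(\fX;\Q)$ is the fiber of
\[
(\spe\circ\ch_i)_i\colon\KK(\fX_k;\Q)\to\prod_{i\ge1}D^{<i}(\fX_K)[2i].
\]
This is the theorem for flat $\fX$. In general, $\fX$ and $\fX^\fl$ have the same generic fiber. By Lemma \ref{lem:flat}, $\KK^\cts(\fX;\Q)$ is the pullback of $\KK^\cts(\fX^\fl;\Q)$ along $\KK(\fX_k;\Q)\to\KK(\fX^\fl_k;\Q)$. The general case follows.
\end{proof}

\section{The obstruction on a proper scheme}\label{sec:proper}

Now let $K$ and $X$ be as in Theorem \ref{A}. The scheme $X^\fl$ is flat and of finite type over a valuation ring, so it is finitely presented \cite[I.3.4.7]{RG}. Hence the torsion ideal of $\cO_X$ is killed by a power of $p$. We define $M$, $\partial_i$ and $\ch_i^\dR$ for $X$ by restricting to $X^\fl$. For the rest of this section we may then assume that $X$ is flat.

Put $N=R\Gamma(X,\dR_{X/\cO_K})$. By properness, each $N/F^m$ is pseudo-coherent over $\cO_K$, and hence $p$-complete. So there is a filtered map $M\to N$, and
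\[
R\Gamma_\dR(X_K/K)=\lim_m\,(N/F^m)[1/p].
\]

\begin{const}\label{const:sp}
If $K$ is discretely valued, the last limit is $D(\widehat X_K)$, where $\widehat X$ is the $p$-completion. Construction \ref{const:ch} then defines $\ch_i^\dR$.

Let $K$ be perfectoid. Then $k$ is perfect. Since $\cO_{K^\flat}$ is perfect and henselian, there is a map $W=W(k)\to\cO_K$ inducing the identity of $k$. We fix one, and take rigid cohomology over $K_0=W[1/p]$. The scheme $X$ descends to a flat proper scheme $X_0$ over a subring $R_0=W[t_1,\dots,t_r]\subset\cO_K$ with all $|t_a|<1$. Choose $e$ such that all $t_a^e/p$ lie in $\cO_K$. Let $R$ be the image of
\[
W\langle T_1,\dots,T_r,U_1,\dots,U_r\rangle\to\cO_K,\qquad T_a\mapsto t_a,\quad U_a\mapsto t_a^e/p,
\]
and put $\cX=X_0\otimes_{R_0}R$. The $t_a$ are nilpotent in $R/p$, so $R_0\to(R/p)_\red$ factors through $k$. We get a projection
\[
\rho\colon\cX\otimes_R(R/p)_\red=X_k\otimes_k(R/p)_\red\to X_k .
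\]
The completion $\widehat\cX$ is topologically of finite type over $W$. We define $\spe$ as the composite
\[
R\Gamma_\rig(X_k/K_0)\xrightarrow{\rho^*}D(\cX_1^\sharp)\xrightarrow{\spe}D(\widehat\cX_{K_0})\to R\Gamma_\dR(X_K/K).
\]
Any two choices of $(R_0,X_0,R)$ are dominated by a third, so the result does not depend on them.
\end{const}

In the perfectoid case, $M$ is a module over $\dR^\wedge_{\cO_K}$, and it is not rationally equivalent to $N$. The next proposition says that this makes no difference for the vanishing of the obstruction.

\begin{prop}\label{prop:obs}
Let $x\in\KK_j(X_k;\Q)$, let $i\geq1$ and $0\le s\le i$, and put $q=2i-j$. The following are equivalent:
\begin{enumerate}
\item[(a)] $\partial_i(x)$ maps to zero in $H^q(M/F^s)[1/p]$;
\item[(b)] $\partial_i(x)$ maps to zero in $H^q(N/F^s)[1/p]$;
\item[(c)] $\ch_i^\dR(x)\in F^sH^q_\dR(X_K/K)$.
\end{enumerate}
\end{prop}

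\begin{proof}
For discretely valued $K$, this follows from \eqref{eq:absrel} and \eqref{eq:lambda}.

Let $K$ be perfectoid, and keep the notation of Construction \ref{const:sp}. Write $\cD(Z/T)$ for the filtered complex with quotients $R\Gamma(Z,\dR_{Z/T}/F^m)^\wedge[1/p]$. There is a commutative diagram
\[
\begin{tikzcd}
\cD(\cX/\Z)\ar[r]\ar[d]&\cD(\cX/R)\ar[d]\\
\cD(X/\Z)\ar[r,"u"]&\cD(X/R)\ar[r]&\cD(X/\cO_K).
\end{tikzcd}
\]
The class $\rho^*x\in\KK_j(\cX_1;\Q)$ pulls back to $x$ in $\KK_j(X_1;\Q)=\KK_j(X_k;\Q)$. By naturality of \eqref{eq:bei}, $\partial_i(x)$ is the image of $\xi=\partial_i(\rho^*x)$ under the left vertical map. By \eqref{eq:lambda} over $W$, its image in $H^q(N/F^i)[1/p]$ is $\lambda_i\ch_i^\dR(x)$, with $\lambda_i\neq0$. So (b) and (c) are equivalent. Clearly (a) implies (b).

Assume (b). The ring $A=R[1/p]$ is a subring of the field $K$, so $A\to K$ is flat. Properness and base change give
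\[
\cD(X/\cO_K)/F^s\simeq(\cD(\cX/R)/F^s)\otimes_AK.
\]
Hence the image of $\xi$ in $H^q(\cD(\cX/R)/F^s)$ is killed by a nonzero $f\in A$. The element $f$ acts invertibly on $\cD(X/R)/F^s$, because the graded pieces of this complex are $K$-modules. So $\xi$ maps to zero in $H^q(\cD(X/R)/F^s)$. To prove (a), it now suffices to show that $u$ has a filtered retraction.

Put $B=\cD(\cO_K/\Z)$ and $B'=\cD(\cO_K/R)$. Since $K$ is perfectoid, $\bL^\wedge_{\cO_K/\Z}\simeq\cO_K[1]$. The affinoid domain $A$ is generically smooth over $K_0$, and $A\to K$ factors through its fraction field. So $\bL^\wedge_{R/\Z}\otimes_RK$ is a vector space $K^d$ in degree zero. By the transitivity triangle, $\bL^\wedge_{\cO_K/R}$ is pseudo-coherent, and it becomes $V[1]$ after inverting $p$, where $0\to K\to V\to K^d\to0$ is exact. Thus $\gr B=\Sym(K)\to\gr B'=\Sym(V)$ is a polynomial extension. Lifting its monomial basis shows that $B'$ is a completed sum of filtration shifts of $B$, with the unit as one summand.

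Finally, $\dR_{X/R}\simeq\dR_X\otimes_{\dR_{\cO_K}}\dR_{\cO_K/R}$. On each graded piece, this tensor product is computed by a finite bar complex over $\cO_K$. After $p$-completion, that bar complex only involves tensoring with pseudo-coherent complexes, an operation that preserves $p$-completeness of bounded above complexes. Therefore $\cD(X/R)\simeq\cD(X/\Z)\otimes_BB'$, and $u$ has a filtered retraction.
\end{proof}

\section{The order of the obstruction}\label{sec:order}

We keep the notation of Section \ref{sec:proper}, but $X$ is no longer assumed flat. Fix $j$. By Proposition \ref{prop:unif} and Lemmas \ref{lem:flat} and \ref{lem:Zn}, there are compatible homomorphisms
\begin{align*}
\theta_n&\colon\pi_{j-1}\KK(X_n,X_1)\to\bigoplus_iH^{2i-j}(X_n^\fl,\dR/F^i),\\
\theta_\infty&\colon\pi_{j-1}\lim_n\KK(X_n,X_1)\to\bigoplus_iH^{2i-j}(M/F^i),
\end{align*}
whose kernels are killed by one power of $p$. Indeed, to go backwards along a map whose kernel and cokernel are killed by $p^a$, one multiplies by $p^a$, lifts, and multiplies by $p^a$ again. This procedure is natural. The sums are finite, with a range of $i$ that depends only on $X$ and $j$.

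For $y\in\KK_j(X_1)$, let $(o_i(y))_i$ be the image under $\theta_\infty$ of the boundary of $y$. After inverting $p$, the class $o_i(y)$ is a fixed power of $p$ times $\partial_i(y)$. By Lemma \ref{lem:Zn}, there is a constant $c=c(X,j)$ such that the following hold for all $y$ and $n$.
\begin{enumerate}
\item[(i)] If $y$ lifts to $\KK_j(X_n)$, then each $p^co_i(y)$ vanishes in $H^{2i-j}((M\otimes Z_n)/F^i)$.
\item[(ii)] If each $o_i(y)$ vanishes in $H^{2i-j}((M\otimes Z_n)/F^i)$, then $p^cy$ lifts to $\KK_j(X_n)$.
\item[(iii)] If all $o_i(y)$ are zero, then $p^cy$ lifts to $\KK_j^\cts(X)$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{B}]
Put $\delta=\delta(x)$. Choose $y\in\KK_j(X_1)$ lifting $p^{a_0}x$ for some $a_0\geq 0$.

\emph{The upper bound.} For each $i$, put $s=\max(i-\delta,0)$. By Proposition \ref{prop:obs}, the image of $o_i(y)$ in $H^{2i-j}(M/F^s)$ is killed by some $p^b$, and we may take the same $b$ for all $i$. So $p^bo_i(y)$ comes from $F^sM/F^iM$.

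The quotient $(M\otimes Z_n)/F^i$ is unchanged if we replace $M$ by $M/F^iM$ with its induced filtration. After this replacement, the map $p^{n(i-s)}\colon F^sM\to M=M\otimes Z_n$ factors as
\[
F^sM\simeq F^sM\otimes F^{i-s}Z_n\to F^i(M\otimes Z_n)\to M\otimes Z_n .
\]
Since $i-s\le\delta$, the class $p^{b+n\delta}o_i(y)$ vanishes in $H^{2i-j}((M\otimes Z_n)/F^i)$. By (ii),
\[
\nu_n(x)\le n\delta+a_0+b+c.
\]

If $K$ is discretely valued, the ideal of $X_k$ in $X_1$ is nilpotent, so $a_0$ can be chosen independently of $x$. The same holds for $b$. Indeed, $H^{2i-j}(N/F^s)$ is finitely generated, so by \eqref{eq:absrel} the $p$-power torsion of $H^{2i-j}(M/F^s)$ has finite exponent.

\emph{The lower bound.} We may assume $\delta>0$. There is an $i$ with $\ch_i^\dR(x)\notin F^{s+1}$, where $s=i-\delta$, and necessarily $0\le s<i$. Put $q=2i-j$. By Proposition \ref{prop:obs}, $o_i(y)$ has nonzero image in $H^q(N/F^{s+1})[1/p]$. As $N/F^{s+1}$ is pseudo-coherent, there is a map $f\colon N/F^{s+1}\to\cO_K[-q]$ with $f(o_i(y))\ne0$. Define a homomorphism
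\[
\Lambda\colon\KK_j(X_1)\to\cO_K,\qquad\Lambda(y')=f(o_i(y')).
\]

Let $\cO_K\{s\}$ denote $\cO_K$ with $F^a=\cO_K$ for $a\le s$ and $F^a=0$ for $a>s$. Then $f$ defines a filtered map $M\to\cO_K\{s\}[-q]$, and
\[
(\cO_K\{s\}\otimes Z_n)/F^i=\cO_K/p^{n(i-s)}=\cO_K/p^{n\delta}.
\]
By (i), we have $p^c\Lambda(y')\in p^{n\delta}\cO_K$ whenever $y'$ lifts to $\KK_j(X_n)$.

Suppose that $p^ax$ lifts to $\KK_j(X_n)$, and let $y'$ be the restriction of a lift to $X_1$. The class $p^{a_0}y'-p^ay$ vanishes on $X_k$, so it is torsion and is killed by $\Lambda$. Hence $p^{a+c}\Lambda(y)\in p^{n\delta}\cO_K$. Normalizing the valuation by $v(p)=1$, we obtain
\[
\nu_n(x)\ge n\delta-c-v(\Lambda(y)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
After scaling, we may assume that $x$ comes from a class $y\in\KK_j(X_1)$. Clearly (1) implies (2).

Assume (2). Then one nonzero multiple of $x$ lifts to every $X_n$. The cokernel of $\KK_j(X_n)\to\KK_j(X_k)$ is $p$-power torsion, so $\nu_n(x)$ is bounded. Theorem \ref{B} gives $\delta(x)=0$, which is (3).

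Assume (3). By Proposition \ref{prop:obs} with $s=i$, all $o_i(y)$ are torsion. By (iii), a nonzero multiple of $y$ lifts to $\KK_j^\cts(X)$, which is (1).
\end{proof}

\begin{rmk}[The semistable case]\label{rmk:HK}
Let $K$ be discretely valued with uniformizer $\pi$, and let $X$ be semistable. Write $\phi\colon H^q_\rig(X_k/K_0)\to H^q_{\rm HK}$ for the natural map to rational Hyodo--Kato cohomology. On $\KK_0$ one has $\ch_{\rm HK}=\phi\circ\ch$ \cite[\S3]{BLMP}.

Let $\mathcal S$ be the divided power envelope of $W(k)[t]\to\cO_K$, $t\mapsto\pi$, with log structure given by $t$. The Hyodo--Kato isomorphism is obtained from the Frobenius-equivariant section $\sigma$ of $H^q_{\rm crys}(X_1/\mathcal S)[1/p]\to H^q_{\rm HK}$ by setting $t=\pi$ \cite[\S5]{HK}. Frobenius is bijective on $H^q_\rig$, and it is $t$-adically contracting on the kernel of this projection. So the pullback $H^q_\rig\to H^q_{\rm crys}(X_1/\mathcal S)[1/p]$ equals $\sigma\phi$. Thus the Hyodo--Kato isomorphism carries $\ch_{\rm HK}$ to $\ch^\dR$, and Theorem \ref{A} for $j=0$ becomes \cite[Theorem B]{BLMP}.
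\end{rmk}

\section{Three counterexamples}\label{sec:ex}

\subsection{Imperfect residue fields}
\begin{proof}[Proof of Theorem \ref{D}(1)]
Let $C\subset\cO_K$ be a Cohen ring, and choose $t\in C^\times$ whose residue $\bar t$ is not in $k^p$. With $S$ and $\ell$ as in Example \ref{ex:L}, put
\[
X=S\otimes\cO_K,\qquad x=\ell\cdot\{\bar t\}\in\KK_1(X_k;\Q).
\]
The Chern character of $\{\bar t\}$ lies in the odd part of $H^*_{\rm crys}(k/C)$, which is zero. By multiplicativity, the Chern character of $x$ in $H^*_{\rm crys}(X_k/C)[1/p]$ vanishes.

The class $x$ is pulled back from the class $\ell\cdot\{t\}$ on the special fiber of $S\times\mathbb G_m$ over $\Z_p$. Apply \eqref{eq:lambda} to that scheme and use the naturality of \eqref{eq:bei}. It follows that $\partial_2(x)$ is the image of a nonzero $\Q_p$-multiple of $c_1(L)\cup d\log t$. Now use the K\"unneth formula and project the de Rham cohomology of $S$ to $H^2(S,\cO)[-2]$. By Example \ref{ex:L}, this sends $\partial_2(x)$ to a nonzero multiple of $d\log t$ in
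\[
H^1\bigl((\dR_{\cO_K}/F^2)^\wedge\bigr)[1/p]=\widehat\Omega^1_K/dK ,
\]
where $\widehat\Omega^1_K$ is the module of continuous differentials over $\Q_p$. It remains to show that $d\log t\notin dK$.

Suppose that $d\log t=dg$. The extension $K/C[1/p]$ is finite, so by taking traces we may assume that $g\in C[1/p]$. Extend $t$ to a lift $(t,(t_\alpha))$ of a $p$-basis of $k$. Then $C$ is $p$-adically formally \'etale over $\Z_p[t,(t_\alpha)]$. So there is a homomorphism $C\to W(k_{\rm perf})[[T]]$ with $t\mapsto[\bar t](1+T)$ and $t_\alpha\mapsto[\bar t_\alpha]$. The image of $g$ has bounded denominators and has derivative $1/(1+T)$. This is impossible, since $\log(1+T)$ has unbounded denominators.
\end{proof}

\subsection{Deligne's filtration}
\begin{proof}[Proof of Theorem \ref{D}(2)]
We vary \cite[Exercise III.5.9]{Har}. Square-zero thickenings of $\bP^2_{\Z_p}$ by its canonical bundle $\omega$ are classified by $H^1(T\otimes\omega)=H^1(\Omega^1)=\Z_p$. Let $X$ be the thickening with class $p$. Its special fiber is the split thickening, so $\cO(1)$ extends to a line bundle $L'$ on $X_{\F_p}$.

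The obstruction to extending $\cO(m)$ from $\bP^2_{\Z/p^n}$ to $X_n$ is $\pm mp\in H^2(\omega)=\Z/p^n$. Taking determinants, we see that no nonzero multiple of $[L']$ lifts to every $\KK_0(X_n)$. On the other hand, Deligne's filtration depends only on the reduced generic fiber $\bP^2_{\Q_p}$, for which $F^iH^{2i}=H^{2i}$.
\end{proof}

\subsection{Algebraization}
\begin{proof}[Proof of Theorem \ref{D}(3)]
Choose $d\ge4$ prime to $p$, and let $\Sigma_0\subset\bP^3_{\Z_p}$ be the surface $x_0^d+x_1^d=x_2^d+x_3^d$. By the Baire category theorem, there is a point $a\in\Sigma_0(\Z_p)$ that is generic over $\Q$. Let $P$ be the blowup of $\bP^3$ along $a$, and let $\Sigma\subset P$ be the strict transform of $\Sigma_0$. Put $X=P\sqcup_\Sigma P$. This scheme is flat and projective over $\Z_p$.

Let $h$ and $e$ be the hyperplane class and the exceptional class. On either fiber of $P$, the group $\CH^2\otimes\Q$ has basis $h^2,e^2$, and it injects into cohomology. The class $\gamma=h^2+de^2$ spans the classes of degree zero on $\Sigma$. Its restriction to $\Sigma$ is $h^2-d[a]$.

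On the generic fiber, $h^2-d[a]$ is not torsion. Otherwise it would be torsion already over the function field of $\Sigma_0$ over $\Q$. This would give a rational decomposition of the diagonal and force $H^0(\Sigma_0,\Omega^2)=0$ \cite{BS}, contrary to $d\geq 4$. Hence $\CH^2(P_{\Q_p})\otimes\Q\to\CH^2(\Sigma_{\Q_p})\otimes\Q$ is injective. Consequently, $\ch_2$ of any class in $\KK_0(X_{\Q_p};\Q)$ has the same restriction to the two copies of $P$.

On the special fiber, $h^2-d[a]$ is torsion, since it is a zero-cycle of degree zero over a finite field. Rational $K$-theory of $\F_p$-schemes satisfies Mayer--Vietoris for closed covers \cite{GH}. So there is a class $x\in\KK_0(X_{\F_p};\Q)$ whose restrictions to the two components have Chern characters $\gamma$ and $0$. The surface $\Sigma_{\Q_p}$ has no odd cohomology, so $H^{2i}_\dR(X_{\Q_p})$ injects into $H^{2i}_\dR(P_{\Q_p})^{\oplus2}$. Therefore $\ch_i^\dR(x)=0$ for $i\ne2$, and $\ch_2^\dR(x)=(\gamma,0)$. By the previous paragraph, this class does not come from $\KK_0(X_{\Q_p};\Q)$.

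By Theorem \ref{A}, the class $x$ lifts to $\KK_0^\cts(X;\Q)$ provided that $H^4(X_{\Q_p},\dR/F^2)=0$. We check this on the generic fiber. We have $H^4(\cO_X)=0$ for dimension reasons. Since $X$ is a reduced local complete intersection, $\bL_X=\Omega^1_X$. The sequence
\[
\Omega^1_X\to\Omega^1_P\oplus\Omega^1_P\to\Omega^1_\Sigma\to0
\]
is exact, and the kernel of its first map is supported on the surface $\Sigma$. As $H^2(\Sigma,\Omega^1)=0$ and $H^3(P,\Omega^1)=0$, we get $H^3(X,\Omega^1_X)=0$. This gives the required vanishing.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AMMN} B.~Antieau, A.~Mathew, M.~Morrow, T.~Nikolaus, \emph{On the Beilinson fiber square}, Duke Math. J. 171 (2022); arXiv:2003.12541.
\bibitem{Bei} A.~Beilinson, \emph{Relative continuous $K$-theory and cyclic homology}, M\"unster J. Math. 7 (2014), 51--81.
\bibitem{Ber} P.~Berthelot, \emph{Finitude et puret\'e cohomologique en cohomologie rigide}, Invent. Math. 128 (1997), 329--377.
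\bibitem{Bha} B.~Bhatt, \emph{Completions and derived de Rham cohomology}, arXiv:1207.6193.
\bibitem{BdJ} B.~Bhatt, A.~J.~de Jong, \emph{Crystalline cohomology and de Rham cohomology}, arXiv:1110.5001.
\bibitem{BLMP} F.~Binda, T.~Lundemo, A.~Merici, D.~Park, \emph{On the $p$-adic deformation problem for the $K$-theory of semistable schemes}, arXiv:2601.14146.
\bibitem{BEK} S.~Bloch, H.~Esnault, M.~Kerz, \emph{$p$-adic deformation of algebraic cycle classes}, Invent. Math. 195 (2014), 673--722.
\bibitem{BS} S.~Bloch, V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983), 1235--1253.
\bibitem{DGM} B.~Dundas, T.~Goodwillie, R.~McCarthy, \emph{The local structure of algebraic $K$-theory}, Springer, 2013.
\bibitem{GR} O.~Gabber, L.~Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.
\bibitem{GH} T.~Geisser, L.~Hesselholt, \emph{On the relative and birelative algebraic $K$-theory of rings of finite characteristic}, J. Amer. Math. Soc. 24 (2011), 29--49.
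\bibitem{Gil} H.~Gillet, \emph{Riemann--Roch theorems for higher algebraic $K$-theory}, Adv. Math. 40 (1981), 203--289.
\bibitem{GL} O.~Gregory, A.~Langer, \emph{A log-motivic cohomology for semistable varieties and its $p$-adic deformation theory}, arXiv:2108.02845.
\bibitem{Guo} H.~Guo, \emph{Crystalline cohomology of rigid analytic spaces}, arXiv:2112.14304.
\bibitem{Har} R.~Hartshorne, \emph{Algebraic geometry}, Springer, 1977.
\bibitem{Hu} X.~Hu, \emph{On the algebraic $K$-theory of smooth schemes over truncated Witt vectors}, arXiv:2507.12458.
\bibitem{HK} O.~Hyodo, K.~Kato, \emph{Semi-stable reduction and crystalline cohomology with logarithmic poles}, Ast\'erisque 223 (1994), 221--268.
\bibitem{Ill} L.~Illusie, \emph{Complexe cotangent et d\'eformations II}, Lecture Notes in Math. 283, Springer, 1972.
\bibitem{Jan} U.~Jannsen, \emph{Mixed motives and algebraic $K$-theory}, Lecture Notes in Math. 1400, Springer, 1990.
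\bibitem{KM} S.~Kelly, M.~Morrow, \emph{$K$-theory of valuation rings}, Compos. Math. 157 (2021), 1121--1142.
\bibitem{Lod} J.-L.~Loday, \emph{Cyclic homology}, second edition, Springer, 1998.
\bibitem{Ogu} A.~Ogus, \emph{The convergent topos in characteristic $p$}, The Grothendieck Festschrift III, Birkh\"auser, 1990, 133--162.
\bibitem{Pet} D.~Petrequin, \emph{Classes de Chern et classes de cycles en cohomologie rigide}, Bull. Soc. Math. France 131 (2003), 59--121.
\bibitem{RG} M.~Raynaud, L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. 13 (1971), 1--89.
\bibitem{Tot} B.~Totaro, \emph{Hodge theory of classifying stacks}, Duke Math. J. 167 (2018), 1573--1621.
\end{thebibliography}

\end{document}
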